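\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{{\mathbb{F}_q}}
\newcommand{\Fpbar}{{\overline{\mathbb{F}}_p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Zl}{{\mathbb{Z}_\ell}}
\newcommand{\Ql}{{\mathbb{Q}_\ell}}
\newcommand{\Qlbar}{{\overline{\mathbb{Q}}_\ell}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\sha}{\mathrm{Sha}}
\newcommand{\tensor}{\otimes}
\newcommand{\SL}{\mathrm{SL}}
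\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\rk}{Rank}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\lie}{Lie}

\begin{document}
\title[Rational curves on elliptic surfaces]{Rational curves on elliptic
surfaces and\\ capitulation of Tate--Shafarevich groups\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Ulmer \cite{U07} found a parity argument in linear algebra which forces
the $L$-function of an elliptic curve over a function field to acquire
central zeros in Kummer extensions.  We show here that, by moving the
branch points of the extension, one can steer the cohomology class
responsible for such a zero.  The rational point which accounts for the
zero can then be made to trivialize a torsor chosen in advance.  This
produces rational curves on elliptic surfaces which have no section.

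Throughout, $p$ is an arbitrary prime and $k=\Fpbar$.  A finite
extension of $k(t)$ is called \emph{rational} if it has the form $k(u)$.
The \emph{period} of a curve $X$ of genus one over a field $F$ is the
order of its class in $H^1(F,E)$, where $E$ is the Jacobian of $X$.

\begin{thm}\label{thm:curves}
  Let $X$ be a smooth, proper, geometrically connected curve of genus
  one over $F=k(t)$, with Jacobian $E$ and regular proper model
  $\XX\to\P^1$.  Assume that $j(E)\notin k$ and that the period of $X$
  is prime to $p$.  For each place $v$ of $F$ let $m_v$ be the period of
  $X$ over the completion $F_v$.  The following are equivalent.
  \begin{enumerate}
  \item $\sum_v(1-1/m_v)<2$.
  \item $X$ has a point over some rational extension of $F$.
  \item For every integer $R$ there is a separable rational extension
    $K$ of $F$ with $X(K)\ne\emptyset$ and $\rk E(K)\ge R$.
  \item The surface $\XX$ contains infinitely many rational curves.
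  \end{enumerate}
\end{thm}

The $m_v$ are the multiplicities of the fibers, and (1) says that the
base orbifold has positive Euler characteristic.  Thus the
Riemann--Hurwitz formula is the only obstruction to a rational
multisection, however large the period and the geometric genus may be.
For example, let $p\ne3$ and let $\XX$ be a smooth surface of bidegree
$(n,3)$ in $\P^1\times\P^2$ whose smooth fibers over $\P^1$ vary in
moduli.  A triple line among the fibers would force $\XX$ to be singular,
so every $m_v$ is 1, and $\XX$ has a Zariski dense set of rational
curves.  For $n\ge3$ these surfaces have Kodaira dimension one.

The main step is a capitulation theorem for the Tate--Shafarevich group
$\sha(E/F)=\ker\left(H^1(F,E)\to\prod_vH^1(F_v,E)\right)$, which holds
over any function field.  The \emph{gonality} of a function field $K$
over $k$ is the least degree of $K$ over a subfield $k(u)$.

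\begin{thm}\label{thm:sha}
  Let $F$ be the function field of a curve over $k$ and let $E$ be an
  elliptic curve over $F$ with $j(E)\notin k$.  There is a constant
  $\gamma$ with the following property.  For every finite subgroup
  $\Sigma\subset\sha(E/F)$ of order prime to $p$ and every integer $R$,
  there is a finite separable extension $K/F$ of gonality at most
  $\gamma$ such that $\Sigma$ maps to zero in $\sha(E/K)$ and
  $\rk E(K)\ge R$.  If $F=k(t)$, one may take $\gamma=1$.
\end{thm}

In particular, a genus one curve over $\Fq(t)$ with non-constant
$j$-invariant, period prime to $p$, and points everywhere locally has
infinitely many points over an extension of the form $\F_r(u)$.  No
finiteness of $\sha$ is assumed.

Often one radical suffices, and then the extension has the least degree
that the period allows.

\begin{thm}\label{thm:radical}
  Let $E$ be an elliptic curve over $F=k(t)$ with a place of
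  multiplicative reduction and with conductor of odd degree.  Let
  $\ell\ne p$ be an odd prime which does not divide the order of the
  component group of $E$ at any place, and let $X$ represent an element
  of order $\ell$ in $\sha(E/F)$.  Then $X$ has a point over
  \[ k(y),\qquad y^\ell=\frac{t-a}{t-b}, \]
  for a Zariski dense set of pairs $(a,b)\in k^2$.
\end{thm}

\subsection{}
The closest earlier result is \cite[Theorem~1.3]{U07}, which gives
unbounded \emph{analytic} rank over rational extensions.  With the
conjecture of Birch and Swinnerton-Dyer it predicts
Theorem~\ref{thm:curves} when $X=E$.  That is the easy case here.  Our
concern is the first point on a non-trivial torsor, about which the rank
says nothing.  For K3 surfaces, rational multisections were constructed
in characteristic zero by Bogomolov and Tschinkel \cite{BT00}, who also
showed that rational curves can be unexpectedly abundant over $\Fpbar$
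\cite{BT05}.  Heegner points were used to split torsors over solvable
number fields by \c{C}iperiani and Wiles \cite{CW}.

Three ideas in the proof come from elsewhere.  The forced eigenvalue is
Ulmer's \cite[Proposition~2.1]{U07}.  The use of large monodromy and
Chebotarev's theorem to produce Frobenius-fixed classes with prescribed
residues is due to Schoen \cite{Schoen}, who then assumed the Tate
conjecture in order to make the classes algebraic.  We avoid that
assumption by arranging that the relevant twisted $L$-function has a
simple zero, so that Qiu's Gross--Zagier formula \cite{Qiu} applies
whatever the analytic rank of $E$ itself may be.  Producing simple zeros
by monodromy for use in such a formula goes back to \cite{U05}.

\subsection{}
Section~\ref{s:la} contains the linear algebra.
Section~\ref{s:coh} translates capitulation into a statement about
lattices, and Section~\ref{s:mon} computes a monodromy group.  These are
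combined in Section~\ref{s:points}, and the three theorems are deduced in
Sections~\ref{s:sha} and \ref{s:curves}.  Section~\ref{s:rem} records
what the method does not prove.

\section{Linear algebra}\label{s:la}

\subsection{}\label{ss:setting}
Let $\ell$ be a prime and $L=\Ql(\mu_\ell)$, a field of degree $\ell-1$
over $\Ql$.  Let $W$ be an $L$-vector space of odd dimension $N\ge3$ with
a non-degenerate symmetric $\Ql$-bilinear form $\langle\,,\rangle$
invariant under $\mu_\ell$.  Let $\bS$ be the algebraic group over $\Ql$
of $L$-linear isometries of $W$ with $L$-determinant 1.

We have $W\tensor_\Ql\Qlbar=\bigoplus_{\chi\ne1}W_\chi$, where $\chi$
runs through the non-trivial characters of $\mu_\ell$.  Each $W_\chi$ has
dimension $N$, is dual to $W_{\chi^{-1}}$, and is orthogonal to the
remaining summands.  So $\bS=\SO(W)$ if $\ell=2$.  If $\ell$ is odd, then
$\bS$ becomes $\prod\SL(W_\chi)$ over $\Qlbar$, with one factor for each
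pair $\{\chi,\chi^{-1}\}$.  Since $\gal(\Qlbar/\Ql)$ permutes these
factors transitively, $\lie\bS$ is a simple Lie algebra over $\Ql$ in
both cases.

For $\ell$ odd, call an isometry $g$ of $W$ \emph{admissible} if
$g\zeta=\zeta^{-1}g$ for all $\zeta\in\mu_\ell$, and put $g^\sharp=g^2$.
For $\ell=2$, call $g$ admissible if $\det g=1$, and put $g^\sharp=g$.
In both cases $g^\sharp$ is $L$-linear.  An admissible $g$ is
\emph{regular} if 1 is a simple root of the characteristic polynomial of
$g^\sharp$ over $L$.

\begin{prop}\label{prop:la}
  Let $\Gamma$ be a compact group of isometries of $W$ containing an open
  subgroup of $\bS(\Ql)$.  If $\ell$ is odd, assume that $\Gamma$
  contains an admissible element and that each of its elements is
  $L$-linear or admissible.  Let $c\subset W$ be a $\Gamma$-stable coset
  of a $\Zl$-lattice in $W$.  Then $\Gamma$ has a non-empty open subset
  consisting of regular admissible elements $g$ such that $g^\sharp$ fixes
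  a vector of $c$.
\end{prop}

The proof occupies the rest of this section.  The first lemma is, for
odd $\ell$, the case $a=2$ of \cite[Proposition~2.1]{U07}.

\begin{lemma}\label{lemma:fixed}
  An admissible isometry $g$ has a non-zero fixed vector.
\end{lemma}

\begin{proof}
  For $\ell=2$ this is the standard fact about rotations in odd
  dimension.  For $\ell$ odd, $g$ interchanges $W_\chi$ and
  $W_{\chi^{-1}}$.  On $W_\chi$ consider the alternating form
  \begin{equation}\label{eq:alt}
    \langle x,gy\rangle-\langle y,gx\rangle=\langle x,gy-g^{-1}y\rangle.
  \end{equation}
  Its radical is the fixed space of $g^2$ in $W_\chi$.  As $N$ is odd,
  the radical contains some $y\ne0$.  Then $y+gy$ is non-zero and fixed
  by $g$, so 1 is an eigenvalue of $g$.
\end{proof}

\begin{lemma}\label{lemma:one}
  Under the hypotheses of Proposition~\ref{prop:la}, some regular
  admissible element of $\Gamma$ fixes a vector of $c$.
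\end{lemma}

\begin{proof}
  We first choose an admissible $\tau\in\Gamma$ of finite order prime to
  $\ell$.  If $\ell=2$, take $\tau=1$.  If $\ell$ is odd, $\Gamma$ has an
  open pro-$\ell$ subgroup, so its Sylow 2-subgroups are finite.  Such a
  subgroup is not contained in the index two subgroup of $L$-linear
  elements, and we take for $\tau$ any admissible element of it.

  The average of a $\tau$-orbit in $c$ lies in $c$, so $c\cap W^\tau$ is
  a non-empty open subset of the fixed space $W^\tau$.  This space is
  non-zero by Lemma~\ref{lemma:fixed}, and it is non-degenerate because
  $\tau$ has finite order.  Hence there is $w\in c\cap W^\tau$ with
  $\langle w,w\rangle\ne0$.  The radical of $Lw$ is a proper
  $L$-subspace, hence zero, and so $W=Lw\oplus W'$ with $W'=(Lw)^\perp$.
  Both summands are stable under $L$ and $\tau$, and $\dim_LW'=N-1$ is
  even.

  Let $\bS'\subset\bS$ be the stabilizer of $w$.  It is connected, being
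  $\SO(W')$ or a form of $\prod\SL(W'_\chi)$.  The condition on
  $u\in\bS'$ that $(\tau u)^\sharp-1$ be invertible on $W'$ is Zariski
  open.  We claim that it can be satisfied over $\Qlbar$.  If $\ell=2$,
  take $u=-1$ on $W'$.  If $\ell$ is odd, we may treat each pair
  $\{\chi,\chi^{-1}\}$ separately.  As $u$ runs through $\SL(W'_\chi)$,
  the form $\langle x,\tau uy\rangle$ runs through all bilinear forms on
  $W'_\chi$ with a certain fixed non-zero determinant.  In even
  dimension one of these is alternating.  For that $u$ and $g=\tau u$,
  the form \eqref{eq:alt} is non-degenerate on $W'_\chi$.  So $g^2$ has no
  non-zero fixed vector in $W'_\chi$, nor in $gW'_\chi=W'_{\chi^{-1}}$.
  This proves the claim.

  The group $\Gamma\cap\bS'(\Ql)$ is open in $\bS'(\Ql)$, hence Zariski
  dense in $\bS'$, and so it contains an element $u$ satisfying the
  condition.  Then $\tau u$ is admissible and regular, and it fixes $w$.
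\end{proof}

\subsection{}
Let $g_0\in\Gamma$ and $w\in c$ be given by Lemma~\ref{lemma:one}.  Every
$g\in\Gamma$ near $g_0$ is admissible.  By Lemma~\ref{lemma:fixed} we may
write $\det_L(T-g^\sharp)=(T-1)Q_g(T)$, where $Q_g$ depends continuously
on $g$.  Since $Q_{g_0}(1)\ne0$, every $g$ near $g_0$ is regular.  The
vector
\[ w_g=Q_g(1)^{-1}Q_g(g^\sharp)\,w \]
is fixed by $g^\sharp$ by the Cayley--Hamilton theorem.  It depends
continuously on $g$, and $w_{g_0}=w$.  As $c$ is open, $w_g\in c$ for $g$
near $g_0$.  Proposition~\ref{prop:la} follows.

\section{Cohomology}\label{s:coh}
From now on $F$ is the function field of a smooth, proper, connected
curve $C$ over $k$, $E$ is an elliptic curve over $F$ with
$j(E)\notin k$, and $\ell\ne p$ is a prime.

\subsection{}\label{ss:H}
Let $j:U\hookrightarrow C$ be the locus of good reduction.  View
$T=T_\ell E$ and $V=T\tensor\Ql$ as lisse sheaves on $U$, and put
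\[ H(F)=H^1(C,j_*V). \]
This is the image of $H^1_c(U,V)$ in $H^1(U,V)$, and also the kernel of
$H^1(U,V)\to\bigoplus_{v\notin U}H^1(F_v,V)$.  The Weil pairing and
Poincar\'e duality give it a non-degenerate symmetric form with values in
$\Ql$.  Let $\Lambda(F)\subset H(F)$ be the image of $H^1_c(U,T)$.  It is
a $\Zl$-lattice.

The group $E(F)$ is finitely generated.  Each $E(F_v)$ is an extension of
the finite component group $\Phi_v$ by an $\ell$-divisible group.  So
the Kummer map embeds
\[ P(F)=E(F)\tensor\Ql \]
in $H(F)$, and $E(F_v)\tensor\Ql/\Zl=0$.  The composite
\[ \delta:H(F)\subset H^1(U,V)\to H^1(U,E[\ell^\infty])\to H^1(F,E) \]
vanishes on $\Lambda(F)+P(F)$.

Let $K/F$ be a finite separable extension, with covering $\pi:C_K\to C$.
Since $\pi_*\pi^*=[K:F]$, we may use $\pi^*$ to regard $H(F)$ as a
subspace of $H(K)$.  Then $\Lambda(F)\subset\Lambda(K)$ and
$P(F)\subset P(K)$, and $\delta$ commutes with restriction from $F$ to
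$K$.  Thus $\delta(h)$ becomes trivial over $K$ as soon as
$h\in\Lambda(K)+P(K)$.

\begin{lemma}\label{lemma:delta}
  The image of $\delta$ is $\sha(E/F)[\ell^\infty]$.  If $\ell$ does not
  divide the order of any $\Phi_v$, then every element of
  $\sha(E/F)[\ell]$ is $\delta(h/\ell)$ for some $h\in\Lambda(F)$.
\end{lemma}

\begin{proof}
  Since $E(F_v)\tensor\Ql/\Zl=0$, the group $\sha(E/F)[\ell^\infty]$ is
  the image of the everywhere locally trivial classes in
  $H^1(F,E[\ell^\infty])$.  These are the classes which come from
  $H^1_c(U,E[\ell^\infty])$.  The cokernel of
  $H^1_c(U,V)\to H^1_c(U,E[\ell^\infty])$ is the torsion subgroup of
  $H^2_c(U,T)$, which is finite.  So the image of $\delta$ is a subgroup
  of finite index in $\sha(E/F)[\ell^\infty]$.

  Now $\sha(E/F)$ is the Brauer group of the elliptic surface $\EE$
  attached to $E$ \cite[\S4]{Br}.  The quotient of its $\ell$-part by the
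  maximal divisible subgroup is dual to the $\ell$-power torsion of the
  N\'eron--Severi group of $\EE$ \cite[\S8]{Br}.  That group is
  torsion-free, because $\EE$ has a section and a singular fiber
  \cite[Theorem~3.1]{Shioda}.  Hence $\sha(E/F)[\ell^\infty]$ is
  divisible, and the first assertion follows.

  For the second, let $\delta(h')$ be killed by $\ell$.  The image of
  $\ell h'$ in the subgroup $H^1(U,E[\ell^\infty])$ of
  $H^1(F,E[\ell^\infty])$ comes from $E(F)\tensor\Ql/\Zl$.  After changing
  $h'$ by an element of $P(F)$ we may assume this image is zero, so that
  $h=\ell h'$ lifts to some $z\in H^1(U,T)$.  For $v\notin U$, the
  restriction of $z$ to $H^1(F_v,T)$ is torsion.  The torsion subgroup of
  $H^1(F_v,T)$ is $E(F_v)[\ell^\infty]$ modulo its divisible part, namely
  $\Phi_v[\ell^\infty]=0$.  So $z$ comes from $H^1_c(U,T)$, and
  $h\in\Lambda(F)$.
\end{proof}

\begin{lemma}\label{lemma:trace}
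  If $\pi:C_K\to C$ is \'etale over $C\setminus U$ and totally ramified
  over some point of $U$, then $\pi_*\Lambda(K)=\Lambda(F)$.
\end{lemma}

\begin{proof}
  The locus of good reduction over $K$ is $U_K=\pi^{-1}(U)$.  Because of
  the totally ramified point, $U_K\to U$ does not factor through a
  non-trivial connected \'etale covering.  So $\pi_1(U_K)\to\pi_1(U)$ is
  surjective, and
  $\pi^*:H^1(U,E[\ell^\infty])\to H^1(U_K,E[\ell^\infty])$ is injective.
  Its Pontryagin dual $\pi_*:H^1_c(U_K,T)\to H^1_c(U,T)$ is therefore
  surjective.
\end{proof}

\section{Monodromy}\label{s:mon}

\subsection{}\label{ss:suitable}
Let $t\in F$ be such that $F/k(t)$ is finite and separable, of degree
$d$.  Call a place of $F$ \emph{special} if it is ramified over $k(t)$ or
is a place of bad reduction of $E$.  Let $S\subset\P^1$ be the set of
values of $t$ at the special places.  We say that $t$ is \emph{suitable}
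if:
\begin{enumerate}
\item all ramification indices of $t$ are at most 2, no place of bad
  reduction is ramified, and $t$ is injective on the special places;
\item $E$ has a place $v_0$ of multiplicative reduction;
\item the conductor $\n$ of $E$ has odd degree.
\end{enumerate}
Condition (1) is automatic if $F=k(t)$, which is the only case needed for
Theorems~\ref{thm:curves} and \ref{thm:radical}.  In this section and the
next, $t$ is assumed suitable.  Fix a finite field
$\Fq\supset\mu_\ell(k)$ and models of $C$, $t$, and $E$ over it, such
that $v_0$ is rational and the reduction there is split.

\subsection{}\label{ss:family}
Let $B\subset\A^2_\Fq$ be the set of $(a,b)$ with $a\ne b$ and
$a,b\notin S$.  Define $\CC\subset C\times\P^1\times B$ by
\[ t=\frac{by^\ell-a}{y^\ell-1},\qquad\text{that is,}\qquad
   y^\ell=\frac{t-a}{t-b}. \]
Then $\CC\to B$ is smooth and proper, and its fiber over $(a,b)\in B(k)$
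is a connected curve with function field $K_{a,b}=F(y)$.  The map
$\pi:\CC\to C\times B$ is a $\mu_\ell$-covering, totally ramified over
$t=a$ and $t=b$ and \'etale elsewhere.

If $\ell$ is odd, let $\CC^+\to B^+$ be the quotient of this family by
the involution $(a,b,y)\mapsto(b,a,1/y)$.  The involution acts freely on
$B$, commutes with the projection to $C$, and inverts the action of
$\mu_\ell$.  If $\ell=2$, put $\CC^+=\CC$ and $B^+=B$.

The pullbacks of $j_!T$ and $j_*V$ to $\CC^+$ are universally locally
acyclic over $B^+$.  Indeed, over $U$ they are lisse, and near the other
points they are \'etale locally constant families.  It follows that the
groups $\Lambda(K_{a,b})\subset H(K_{a,b})$ are the stalks of lisse
sheaves on $B^+$, and so are the spaces
\[ W_{a,b}=\ker\left(\pi_*:H(K_{a,b})\to H(F)\right). \]
Transport along paths in $B^+$ preserves the symmetric forms, and it acts
on the subspace $H(F)$ through $\gal(k/\Fq)$.

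Fix $(a_0,b_0)\in B(k)$, put $W=W_{a_0,b_0}$, and let $\Gamma$ be the
image of the arithmetic fundamental group $\pi_1(B^+)$ in the isometry
group of $W$.  The action of $\mu_\ell$ makes $W$ an $L$-vector space.
By the Grothendieck--Ogg--Shafarevich formula its dimension is
\[ N=\deg\n+4(g_C-1)+4d=\dim H(F)+4d, \]
where $g_C$ is the genus of $C$.  Thus $N$ is odd and at least 5, and we
are in the setting of Subsection~\ref{ss:setting}.  The group $\pi_1(B)$
acts $L$-linearly.  For odd $\ell$ it has index two in $\pi_1(B^+)$,
since $B$ is connected, and the other coset acts by admissible isometries.

\begin{prop}\label{prop:mon}
  $\Gamma$ contains an open subgroup of $\bS(\Ql)$.
\end{prop}

We prove this by restricting to the curve $b=b_0$, where the $W_\chi$ are
middle convolutions in the sense of Katz \cite{RLS}.

\subsection{}
Let $\FF=t_*j_*V\tensor\Qlbar$, a middle extension sheaf of rank $2d$ on
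$\P^1_k$.  By \ref{ss:suitable}(1), the inertia invariants of $\FF$ have
codimension at most 2 at every point, and inertia at $s_0=t(v_0)$ acts by
transvections, not all trivial.

The sheaf $\FF$ is irreducible.  Over the Galois closure of $F/k(t)$ it
is the sum of the $d$ conjugates of $V\tensor\Qlbar$.  Each of these is
irreducible, since the monodromy of $V$ is open in $\SL_2(\Zl)$
\cite{Igusa}.  For each conjugate there is an inertia group over $s_0$
which acts non-trivially on it and trivially on the others.  So they are
pairwise non-isomorphic, and Mackey's criterion applies.

Use the coordinate $t'=1/(t-b_0)$, and put $a'=1/(a-b_0)$.  Then $\FF$ is
lisse at $t'=\infty$, and $(t-a)/(t-b_0)=(a'-t')/a'$.  Let $\LL_\chi$ be
the Kummer sheaf attached to $\chi\ne1$, extended by zero to $\A^1$.  Let
$\MM_\chi$ be the sheaf on the $a'$-line defined by the additive
convolution $\MM_\chi[1]=\FF[1]*_!\LL_\chi[1]$.  Its stalks are
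\[ H^1_c\left(\A^1,\FF\tensor\LL_\chi(a'-t')\right). \]
On the curve $b=b_0$, the sheaf with stalk $W_\chi$ is geometrically
$\MM_\chi$ twisted by a character of finite order.  (Depending on
conventions, $\chi$ may have to be replaced by $\chi^{-1}$ throughout.)

\begin{lemma}\label{lemma:local}
  $\MM_\chi$ is an irreducible middle extension sheaf, and:
  \begin{enumerate}
  \item at each point of $\A^1$ its inertia invariants have codimension
    at most $2$;
  \item inertia at $s_0$ acts by the sum of a tame character $\LL_\chi$
    and $N-1$ trivial characters;
  \item inertia at $\infty$ acts by a character times a non-trivial
    unipotent representation.
  \end{enumerate}
\end{lemma}

\begin{proof}
  This is the standard calculation with the Fourier transform and
  stationary phase; see \cite[\S2]{Laumon} and \cite[\S3.3]{RLS}.  The
  Fourier transform of $\FF$ is an irreducible middle extension $\GG$.
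  As $\FF$ is unramified at $\infty$, the sheaf $\GG$ is lisse away from
  0 and has slopes at most 1 at $\infty$.  Moreover, at 0 the quotient of
  the local representation of $\GG$ by its invariants is trivial of
  dimension $2d$.  So the local monodromy of $\GG$ at 0 is unipotent and
  non-trivial.

  The Fourier transform of $\MM_\chi$ is $\GG\tensor\LL_{\chi^{-1}}$.
  This has no inertia invariants at 0, so it is again an irreducible
  middle extension, and hence so is $\MM_\chi$.  The local representation
  of $\MM_\chi$ at $\infty$ is the local Fourier transform of the tame
  representation of $\GG\tensor\LL_{\chi^{-1}}$ at 0, which gives (3).

  At a finite point, let $\FF'$ and $\MM'$ be the local representations of
  $\FF$ and $\MM_\chi$ modulo their invariants.  Their local Fourier
  transforms differ by the tame twist $\LL_{\chi^{-1}}$.  Hence $\FF'$ and
  $\MM'$ have the same dimension, and $\MM'\cong\FF'\tensor\LL_\chi$ when
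  $\FF'$ is tame.  This gives (1).  At $s_0$ the representation $\FF'$ is
  trivial of dimension one, which gives (2).
\end{proof}

\begin{lemma}\label{lemma:big}
  Let $G$ be the geometric monodromy group of $\MM_\chi$.  Its identity
  component $G^0$ is $\SL_N$ if $\ell$ is odd and $\SO_N$ if $\ell=2$.
\end{lemma}

\begin{proof}
  By purity $G^0$ is semisimple \cite[1.3.9 and 3.4.1]{WeilII}.  By
  Lemma~\ref{lemma:local}(3) it is non-trivial.  The group $G$ permutes
  the $G^0$-isotypic components $M_1,\dots,M_m$ of the generic stalk
  transitively.  Their common dimension is odd, because it divides $N$.
  It is not 1, because $G^0$ is not commutative.  So it is at least 3.

  If $g\in G$ moves $M_i$, then $g-1$ is injective on $M_i$ and has rank
  at least 3.  Hence inertia at finite points preserves every $M_i$.  So
  does inertia at $\infty$, because its elements have scalar semisimple
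  part and their unipotent parts lie in $G^0$.  Since $\P^1$ is simply
  connected, $m=1$.

  The stalk is therefore a tensor product $M\tensor M'$, where $G^0$ acts
  irreducibly on $M$ and trivially on $M'$, and $\dim M\ge2$.  Elements of
  $G$ normalize $\en(M)\tensor1$, so they have the form $g\tensor g'$.  If
  $\dim M'\ge2$, such an element cannot have exactly one eigenvalue
  different from 1, counted with multiplicity.  Indeed its eigenvalues are
  products $\alpha_i\beta_j$, and
  $\alpha_1\beta_1=(\alpha_1\beta_2)(\alpha_2\beta_1)/(\alpha_2\beta_2)$.
  By Lemma~\ref{lemma:local}(2), then, $G^0$ is irreducible.

  An irreducible connected semisimple group normalized by a
  pseudoreflection of determinant $\zeta$ is $\SL_N$ if $\zeta\ne\pm1$,
  and is $\SL_N$ or $\SO_N$ if $\zeta=-1$ \cite[Theorem~1.5]{ESDE}.  Here
  $\zeta$ has order $\ell$, and when $\ell=2$ the group $G^0$ preserves a
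  symmetric form.
\end{proof}

\subsection{}
We can now prove Proposition~\ref{prop:mon}.  Let $\Gamma_1\subset\Gamma$
be the image of the geometric fundamental group of the curve $b=b_0$.  The
identity component $\mathbf{G}$ of its Zariski closure is semisimple and
consists of $L$-linear isometries, so $\mathbf{G}\subset\bS$.  We claim
that equality holds.  For $\ell=2$ this is Lemma~\ref{lemma:big}.

For $\ell$ odd, that lemma says that the semisimple algebra
$\lie\mathbf{G}\tensor\Qlbar$ maps onto each simple factor
$\mathfrak{sl}(W_\chi)$ of $\lie\bS\tensor\Qlbar$.  If it were a proper
subalgebra, two of these projections would have the same kernel.  Then
$\mathfrak{sl}(W_\chi)\cong\mathfrak{sl}(W_{\chi'})$ as representations of
$\Gamma_1$, for some $\chi'\ne\chi^{\pm1}$.  But by
Lemma~\ref{lemma:local}(2), the non-trivial characters of inertia at
$s_0$ occurring in $\mathfrak{sl}(W_\chi)$ are exactly $\chi$ and
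$\chi^{-1}$.  This contradiction proves the claim.

The Lie algebra of the infinite $\ell$-adic Lie group $\Gamma_1$ is a
non-zero subspace of $\lie\bS$.  It is stable under $\Gamma_1$, hence under
$\bS$.  Since $\lie\bS$ is simple over $\Ql$, the two Lie algebras are
equal.  This proves the proposition.

\section{Application to points}\label{s:points}
We need the following consequence of the Gross--Zagier--Zhang formula
over function fields, proved in all characteristics by Qiu \cite{Qiu}.

\begin{thm}[Qiu]\label{thm:GZ}
  Let $A$ be an elliptic curve with non-constant $j$-invariant over a
  global function field $F_0$.
  \begin{enumerate}
  \item If $L(A/F_0,s)$ has a simple zero at $s=1$, then $A(F_0)$ has rank
    one.
  \item Let $F_1/F_0$ be a separable quadratic extension, $K_1/F_1$ a
    finite abelian extension, and $\chi$ a character of $\gal(K_1/F_1)$
    which, as an idele class character, is trivial on the ideles of $F_0$.
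    Suppose that $A$ has split multiplicative reduction at a place which is
    inert in $F_1$ and unramified in $K_1$.  If $L(A/F_1,\chi,s)$ has a
    simple zero at $s=1$, then $\chi$ occurs in $A(K_1)\tensor\C$.
  \end{enumerate}
\end{thm}

Part (1) is the application to elliptic curves given in \cite{Qiu}.  Part
(2) is the usual non-vanishing form of the main formula there.  The root
number is $-1$, so the local signs determine an incoherent quaternion
algebra, ramified at the given place, for which the local toric periods
are non-zero.  The corresponding modular curves parameterize $A$, and for
a suitable parameterization the height of the $\chi$-component of a CM
point is a non-zero multiple of $L'(A/F_1,\chi,1)$.

All three theorems of the introduction rest on the next result.

\begin{thm}\label{thm:kummer}
  Let $t\in F$ be suitable for $E$ and let $h\in\Lambda(F)$.  For a
  Zariski dense set of $(a,b)\in B(k)$, the field $K=K_{a,b}$ satisfies
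  \[ h/\ell\in\Lambda(K)+P(K)\qquad\text{and}\qquad\rk E(K)>\rk E(F). \]
\end{thm}

\begin{proof}
  Enlarge $\Fq$ so that $\gal(k/\Fq)$ acts trivially on
  $\Lambda(F)/\ell\Lambda(F)$.  For $(a,b)\in B(k)$ put
  \[ c_{a,b}=W_{a,b}\cap\left(\Lambda(K_{a,b})-h/\ell\right). \]
  By Lemma~\ref{lemma:trace} there is $\lambda\in\Lambda(K_{a,b})$ with
  $\pi_*\lambda=h$.  Since also $\pi_*(h/\ell)=h$, the vector
  $\lambda-h/\ell$ lies in $c_{a,b}$.  So $c_{a,b}$ is a coset of the
  lattice $W_{a,b}\cap\Lambda(K_{a,b})$.  It depends only on $h$ modulo
  $\ell\Lambda(F)$, and therefore transport along any path in $B^+$
  carries these cosets to one another.  In particular $c_{a_0,b_0}$ is
  stable under $\Gamma$.

  By Subsection~\ref{ss:family} and Proposition~\ref{prop:mon}, the
  hypotheses of Proposition~\ref{prop:la} hold.  By Chebotarev's theorem
  \cite{Serre}, the Frobenius elements of the closed points of any dense
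  open subset of $B^+$ are dense in $\Gamma$.  So there is a Zariski dense
  set of closed points $\beta\in B^+$ with the following property.  If
  $(a,b)\in B(k)$ lies over $\beta$, then the Frobenius $\phi$ of $\beta$
  acts on $W_{a,b}$ by a regular admissible isometry, and $\phi^\sharp$
  fixes a vector $w\in c_{a,b}$.

  Fix such a point, let $\F_r$ be its residue field, and put $K=K_{a,b}$
  and $F_0=\F_r(C)$.  The fixed space $D$ of $\phi^\sharp$ in $W_{a,b}$ has
  dimension one over $L$.  We claim that $D\subset P(K)$.  As $P(K)$ is
  stable under $\mu_\ell$, it is enough to find a point of infinite order
  whose class lies in $D$.

  Suppose that $\ell=2$.  Then $a,b\in\F_r$.  Let $E'$ be the quadratic
  twist of $E$ over $F_0$ by $(t-a)/(t-b)$.  The cohomological formula
  for $L$-functions reads
  \[ L(E'/F_0,s)=\det\left(1-r^{1-s}\phi\,|\,W_{a,b}\right), \]
  and this has a simple zero at $s=1$ because $\phi$ is regular.  By
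  Theorem~\ref{thm:GZ}(1), $E(F_0(y))$ has a point of infinite order with
  trace zero to $F_0$.  Its class lies in $W_{a,b}$ and is fixed by $\phi$.

  Suppose that $\ell$ is odd.  Since $\phi$ is admissible, $\beta$ is
  inert in the double covering $B\to B^+$.  In other words
  $a\in\F_{r^2}$ and $b=a^r$.  Put $F_1=\F_{r^2}F_0$ and $K_1=F_1(y)$.  The
  non-trivial automorphism of $F_1/F_0$ extends to $K_1$ by $y\mapsto1/y$,
  and $\mu_\ell\subset\F_r$, so $K_1/F_0$ is dihedral of degree $2\ell$.
  Let $\chi$ be a non-trivial character of $\gal(K_1/F_1)=\mu_\ell$.  Its
  restriction to the ideles of $F_0$ is its composite with the transfer,
  a character of the dihedral group with values in $\mu_\ell$, and so is
  trivial.  The place $v_0$ has degree one.  It is therefore inert in
  $F_1$, and it is unramified in $K_1$ because $t(v_0)\ne a,b$.  Finally,
  \[ L(E/F_1,\chi,s)=\det\left(1-r^{2-2s}\phi^2\,|\,W_{\chi^{\pm1}}\right), \]
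  where $W_{\chi^{\pm1}}$ is the appropriate eigenspace of
  $W_{a,b}\tensor\Qlbar$.  This has a simple zero at $s=1$ because $\phi$
  is regular.  By Theorem~\ref{thm:GZ}(2), $E(K_1)$ has a point of infinite
  order with trace zero to $F_1$.  Its class lies in $W_{a,b}$ and is fixed
  by $\phi^2$.  This proves the claim.

  The point just found has trace zero, so $\rk E(K)>\rk E(F)$.  Moreover
  $w\in D\subset P(K)$, while $w+h/\ell\in\Lambda(K)$ by the definition of
  $c_{a,b}$.  Hence $h/\ell\in\Lambda(K)+P(K)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sha} and \ref{thm:radical}}\label{s:sha}

\subsection{}
Theorem~\ref{thm:radical} is now immediate.  Its hypotheses say that $t$
is suitable.  By Lemma~\ref{lemma:delta} the class of $X$ is
$\delta(h/\ell)$ with $h\in\Lambda(F)$.  By Subsection~\ref{ss:H} it becomes
trivial over each of the fields $K_{a,b}=k(y)$ supplied by
Theorem~\ref{thm:kummer}.

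For Theorem~\ref{thm:sha} we apply Theorem~\ref{thm:kummer} repeatedly,
and so we must be able to find and then to maintain a suitable function.

\begin{lemma}\label{lemma:start}
  After a finite separable extension of $F$ there is a function $t$
  satisfying \textup{(1)} and \textup{(2)} of
  Subsection~\ref{ss:suitable}.  If $F$ is rational, one can arrange that
  $t$ has degree $1$.
\end{lemma}

\begin{proof}
  If $F$ is rational, then $E$ acquires a place of multiplicative
  reduction over a separable rational extension by
  \cite[Lemmas~9.1 and 9.2]{U07}.  Take for $t$ a generator of that field.

  In general $j(E)$ has a pole, so (2) holds after a finite separable
  extension.  Consider a complete linear system on $C$ of degree at least
  $2g_C+3$.  By Riemann--Roch, every effective divisor of degree at most 4
  imposes independent conditions on it.  Hence the members which contain a
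  divisor of the form $3x$, $2x+2x'$, $2x+v$, or $v+v'$ form a subset of
  codimension at least 2.  Here $x,x'$ are arbitrary points and $v,v'$ are
  places of bad reduction, possibly equal.  A general pencil has no base
  point and avoids this subset.  It defines a separable function satisfying
  (1).
\end{proof}

\begin{lemma}\label{lemma:step}
  Suppose that $t\in F$ has degree $d$ and satisfies \textup{(1)} and
  \textup{(2)} of Subsection~\ref{ss:suitable}, and let $h\in\Lambda(F)$.
  There is a finite separable extension $K/F$ which again has a function
  of degree $d$ satisfying \textup{(1)} and \textup{(2)}, and for which
  $h/\ell\in\Lambda(K)+P(K)$ and $\rk E(K)>\rk E(F)$.
\end{lemma}

\begin{proof}
  If $\deg\n$ is even, choose a separable double covering
  $\P^1_z\to\P^1_t$ which is branched at $s_0=t(v_0)$ and at no other point
  of $S$.  In a coordinate with $s_0=\infty$, one can take $z^2=t-e$ with
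  $e\notin S$ if $p$ is odd, and $z^2+z=t$ if $p=2$.  Since $t$ is \'etale
  over the branch points, $C\times_{\P^1}\P^1_z$ is a smooth connected
  curve on which $z$ has degree $d$ and satisfies (1) and (2).  There is
  one place over $v_0$, again multiplicative, and every other place of bad
  reduction splits.  So the conductor now has degree $2\deg\n-1$.

  We may thus assume that $t$ is suitable.  Let $K=F(y)$ be given by
  Theorem~\ref{thm:kummer}.  The covering $\P^1_y\to\P^1_t$ is \'etale over
  $S$, so $y$ has degree $d$ and satisfies (1) and (2).
\end{proof}

\subsection{}
To prove Theorem~\ref{thm:sha}, make the extension of
Lemma~\ref{lemma:start} and let $\gamma$ be the degree of $t$.  Every field
reached from this one by applications of Lemma~\ref{lemma:step} has
gonality at most $\gamma$.

It suffices to trivialize, one after another, generators of $\Sigma$ of
prime power order.  By Lemma~\ref{lemma:delta} such an element is
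$\delta(h')$ for some $\ell\ne p$ and $h'\in H(F)$.  Write
$\ell^mh'=h+e$ with $h\in\Lambda(F)$, $e\in P(F)$, and $m\ge0$.  If $m>0$,
Lemma~\ref{lemma:step} gives a field $K$ for which
\[ \ell^{m-1}h'=h/\ell+e/\ell\in\Lambda(K)+P(K). \]
After $m$ steps we have $h'\in\Lambda(K)+P(K)$, and $\delta(h')$ is trivial
over $K$.  When all of $\Sigma$ has been trivialized, $R$ further steps with
$h=0$ make the rank at least $R$.  \qed

\section{Proof of Theorem~\ref{thm:curves}}\label{s:curves}
What remains is to remove the multiple fibers.

\begin{lemma}\label{lemma:WC}
  A class in $H^1(F_v,E)$ of order $m$ prime to $p$ becomes trivial over
  every finite separable extension of $F_v$ of degree divisible by $m$.
\end{lemma}

\begin{proof}
  We may assume that $m$ is a power of $\ell$.  Let $I$ be the absolute
  Galois group of $F_v$ and $I'$ that of the extension.  The group
  $H^1(F_v,E)[\ell^\infty]=H^1(I,E[\ell^\infty])$ is Pontryagin dual to
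  $T^I$, and restriction is dual to the norm $T^{I'}\to T^I$.  If the
  reduction is additive, $T^I=0$.  Otherwise $I$ acts unipotently, so
  $T^{I'}=T^I$ and the norm is multiplication by $[I:I']$.
\end{proof}

\subsection{}
Assume (1).  At most three of the $m_v$ exceed 1.  If at most two do, let
$\P^1\to\P^1$ be a cyclic covering, totally ramified at those places, whose
degree is the least common multiple of the $m_v$.  If three do, they are
$(2,2,m)$, $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$.  The corresponding dihedral,
tetrahedral, octahedral, or icosahedral group has order prime to $p$.  It
acts on $\P^1_k$, and the quotient map has three branch points with these
ramification indices.  We move the branch points to the three given places.

In both cases Lemma~\ref{lemma:WC} shows that over a separable rational
extension the class of $X$ lies in $\sha$.  Theorem~\ref{thm:sha} then gives
(3).

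Assume (3), and take $R=1$, so that $X(K)$ is infinite.  Each of its points
defines a map $\P^1\to\XX$ whose image dominates the base.  A given image
arises from at most $[K:F]$ points, and so (4) holds.

Assume (4).  The fibers contain only finitely many rational curves, so some
rational curve dominates the base.  Its function field is a rational
extension of $F$ over which $X$ has a point, which is (2).

Finally, assume that $X(K)\ne\emptyset$ with $K$ rational.  Since the period
is prime to $p$, restriction and corestriction show that $X$ has a point
over the separable closure of $F$ in $K$.  That field is rational by
L\"uroth's theorem, so we may assume that $K/F$ is separable, of degree $n$
say.  Each ramification index over $v$ is the degree of a local extension
over which $X$ has a point, and so is a multiple of $m_v$.  The
Riemann--Hurwitz formula gives
\[ 2n-2\ge n\sum_v(1-1/m_v), \]
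whence (1).  \qed

\section{A remark on the hypotheses}\label{s:rem}
The ground field matters.  A very general elliptic curve of height at least
3 over $\C(t)$ has no non-zero point over any rational extension
\cite{U17}, and in characteristic zero the rank stays bounded in each Kummer
tower \cite{DT}.  Our proof uses the finiteness of the residue fields of
$B^+$ in an essential way.  It also enlarges the field of constants, so for
a curve over $\Fq(t)$ it gives a point over $\F_r(u)$ with no assertion that
$r=q$.

We prove nothing about periods divisible by $p$.  The $p$-part of $\sha(E/F)$
need not be divisible, so already Lemma~\ref{lemma:delta} has no direct
analogue.  We also prove nothing about abelian varieties of higher
dimension, for which no counterpart of Theorem~\ref{thm:GZ} is known in
general.  Finally, the degree of our extension grows with the order of the
class to be trivialized, as it must, and so Theorem~\ref{thm:sha} does not
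imply the finiteness of $\sha$ over $\Fq(t)$.

\end{document}
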